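\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pa}{\partial}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\Cyl}{\operatorname{Cyl}}

\begin{document}

\title{Homology manifold transversality without normal invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Controlled surgery is used to extend the work of Johnston and Ranicki on
transversality and bordism for $ANR$ homology manifolds.

First, we prove transversality for submanifolds of dimension $\geq 5$: a map
from a closed $m$-dimensional homology manifold is $s$-cobordant to one
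transverse to a given subspace with a normal $\R^q$-bundle, whenever
$m-q\geq 5$. The previous bound was $m-q\geq 7$, and its proof required a $TOP$
reduction of the Spivak normal fibration. We need no such reduction.

Second, we determine when transversality holds for $m-q\leq 2$, and show that
neither of the cases $m-q=3,4$ can be added to the theorem unless there are
nonresolvable homology manifolds of that dimension.

Third, we construct in every dimension $\geq 7$ a closed oriented homology
manifold which receives no degree 1 map from a topological manifold. So the
$TOP$ reduction need not exist.
\end{abstract}

\maketitle

\section*{Contents}
\begin{itemize}
\item[~] Introduction
\item[1.] Controlled surgery
\item[2.] Improving approximate homology manifolds
\item[3.] Passage to the limit
\item[4.] Codimension 1 transversality
\item[5.] Codimension $q$ transversality
\item[6.] Submanifolds of dimension at most 4
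\item[7.] Homology manifold bordism and normal invariants
\item[~] References
\end{itemize}

\section*{Introduction}

Transversality holds for differentiable manifolds by Thom \cite{Th}, and for
topological manifolds by Kirby and Siebenmann \cite{KS} and Quinn \cite{Q3}.
For homology manifolds it can fail, and the question is how large the
submanifold must be for it to hold.

An $ENR$ is a locally compact, separable, finite-dimensional $ANR$. An
{\it $m$-dimensional homology manifold} is an $ENR$ with the local homology
groups of $\R^m$. A boundary, if there is one, is a closed
$(m-1)$-dimensional homology manifold subspace along which the local homology
vanishes. A homology manifold is {\it resolvable} if it is the cell-like image
of a topological manifold. Quinn \cite{Q1,Q2} associated to a connected
homology manifold $M$ an integer $i(M)$, which for $m\geq 5$ vanishes exactly
when $M$ is resolvable. Bryant, Ferry, Mio and Weinberger \cite{BFMW}
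constructed examples with $i(M)\neq 0$ for $m\geq 6$.

\medskip
\noindent{\bf Definition} (i) A {\it codimension $q$ bundle subspace} of a space
$P$ is a closed subspace $Q$, with an open neighborhood identified with the
total space of a topological $\R^q$-bundle $\xi$ having zero section $Q$
($q\geq 1$).\\
(ii) A map $f:M\to P$ from an $m$-dimensional homology manifold is
{\it transverse} to $Q$ if $N=f^{-1}(Q)$ is an $(m-q)$-dimensional homology
manifold, and a neighborhood of $N$ has a retraction $r$ onto $N$ such that
$(r,f)$ is an open embedding in the total space of $(f|N)^*\xi$. The germ of
$r$ along $N$ is part of the structure.\\
(iii) The map $f$ is {\it $s$-transverse} if it extends over a homology
manifold $s$-cobordism to a transverse map on the other end.

\medskip
Johnston \cite{Jo} obtained $s$-transversality for $m-q\geq 6$ when $q\geq 3$,
and in a $\pi$-$\pi$ situation when $q=1$. Related results are due to Bryant
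and Mio \cite{BM}. The general statement in the literature is the following.

\medskip
\noindent{\bf Theorem} (Johnston and Ranicki \cite{JR})
{\it A map from a closed oriented $m$-dimensional homology manifold is
$s$-transverse to a codimension $q$ bundle subspace if $m-q\geq 7$.}

\medskip
These authors also allow block bundles, which for $q\leq 2$ are equivalent to
fibre bundles. We keep to fibre bundles, as in \cite{KS}, since a block bundle
has no evident pullback to a space without a cell structure.

The proofs in \cite{Jo,JR} rest on the assertion of Ferry and Pedersen
\cite[16.6]{FP} that the Spivak normal fibration of every homology manifold
has a $TOP$ reduction. Hebestreit, Land, Weiss and Winges \cite{HLWW} showed
that this assertion and the main theorem of \cite{BFMW} cannot both be true
(see also \cite{Err}). They left open which one fails, and the recent account
of Land and Volpe \cite{LV} records only the belief that the assertion is
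incorrect. We use neither statement. Our first result lowers the bound by two
and applies to all homology manifolds, orientable or not.

\begin{theorem}\label{main}
Let $f:M\to P$ be a map from a closed $m$-dimensional homology manifold, and
let $Q\subset P$ be a codimension $q$ bundle subspace. If $m-q\geq 5$ then $f$
is $s$-transverse to $Q$. If $f$ is already transverse near a closed set
$C\subset M$, the $s$-cobordism and the map on it can be taken to be products
near $C$.
\end{theorem}

In particular there are nonresolvable 5-dimensional homology manifolds
(Corollary \ref{five}). A surgery theory in dimension 5 was announced by Ferry
and Johnston, see \cite[\S 8]{Q4}. Our second result concerns the range not
covered by Theorem \ref{main}.

\begin{theorem}\label{low}
Let $f:M\to P$ and $Q$ be as above, with $M$ connected, $m\geq 5$ and
$0\leq n=m-q\leq 4$. Consider the condition
$$(*)\qquad i(M)=0,\ \hbox{or $f$ is homotopic to a map which misses $Q$.}$$
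{\rm (i)} If $(*)$ holds then $f$ is $s$-transverse. The converse is true for
$n\leq 2$. It is true for $n=3$ or $4$ if every closed $n$-dimensional homology
manifold is resolvable.\\
{\rm (ii)} For all such $m$ and $q$ there is an example in which $(*)$ fails.
\end{theorem}

We do not decide the cases $m-q=3,4$. By Theorem \ref{low}, transversality in
either case would produce a nonresolvable homology manifold of that dimension,
and so answer Problem 8.3 or 8.2 of \cite{Q4}.

Our third result shows that a proof of Theorem \ref{main} has to do without a
$TOP$ reduction.

\begin{theorem}\label{nored}
For every $m\geq 7$ there is a closed connected oriented $m$-dimensional
homology manifold which receives no degree 1 map from a closed topological
manifold. Its Spivak normal fibration has no $TOP$ reduction.
\end{theorem}

Thus \cite[16.6]{FP} is false, and the description
$\Omega^H_m(K)\cong\Omega^{TOP}_m(K)[L_0(\Z)]$ of homology manifold bordism in
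\cite{Jo,JR} cannot hold compatibly with fundamental classes.

\medskip
The Spivak fibration is trivial on small open sets, so we prove a relative
transversality theorem for such sets and apply it one chart at a time. In a
chart, the ambient space, the submanifold and the $s$-cobordism are built
together as an inverse limit. The limit process, and the device of inserting a
Wall realization along the boundary of a 2-skeleton, are those of \cite{BFMW}.
Making the insertion compatible with a submanifold is an idea of
\cite[\S 2]{JR}. The gain in dimension comes from never splitting the
submanifold itself along a homology manifold: the relative problem is handled
by control which tends to zero at the edge of the region already treated.

Chapter 1 collects the controlled topology we use. Chapters 2 and 3 contain the
limit construction, Chapters 4 and 5 prove Theorem \ref{main}, and Chapters 6
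and 7 prove Theorems \ref{low} and \ref{nored}.

\section{Controlled surgery}

We recall three theorems of controlled topology. They are usually stated for
compact spaces, and we explain in each case how to obtain the locally compact
and relative forms needed here.

Maps between $ENR$s are proper, except for maps to $\R^q$ or $P$. Sizes in a
control space $B$ are measured by open covers. To say that {\it controlled}
hypotheses give a {\it controlled} conclusion means: for every cover $\alpha$ of
$B$ there is a cover $\beta$, depending only on $B$, $\alpha$ and the
dimensions, such that hypotheses of size $\beta$ give a conclusion of size
$\alpha$. In relative statements $C\subset O\subset B$ are a closed and an open
set, fixed before the covers are chosen. The {\it shells} of $B$ are the compact
sets $\rho^{-1}[j,j+1]$, for a proper function $\rho:B\to[0,\infty)$.

Given $T\to B$, a map $f:W\to T$ is {\it $(\alpha,1)$-connected over $B$} if every
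relative lifting problem for $f$ on a 2-complex can be solved up to a relative
$\alpha$-homotopy over $B$. When $T=B$ this says, up to a change of $\alpha$, that
$f$ has nearly dense image, that points with nearby images are joined by small
arcs, and that small loops bound small discs. We then also say that $W$ is
1-connected over $B$.

Chain complexes consist of locally finite geometric $\Z$-modules, and have
length bounded in terms of the dimensions. For controlled quadratic Poincar\'e
complexes, pairs and algebraic surgery, including Poincar\'e duality over a
subset, see \cite{RY}. We use the controlled Hurewicz and Whitehead theorems
\cite[\S 5]{Q0} without comment. An oriented homology manifold is
$\alpha$-Poincar\'e for every control map and every $\alpha$ \cite{Q1}. A union
of two controlled Poincar\'e pairs along a controlled equivalence of their
boundaries is controlled Poincar\'e.

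A {\it normal map} will mean a degree 1 map from a stably framed manifold. A
normal map to a controlled Poincar\'e pair has a controlled quadratic Poincar\'e
{\it kernel}. Normal bordisms give cobordisms of kernels, and the kernel of a
composite is the orthogonal sum of the kernels \cite{R1,PQR}.

A {\it triad} $Z$ is an $ENR$ with closed $ENR$ subspaces $Z_-$, $Z_+$ and
$Z_0=Z_-\cap Z_+$. We put $\pa Z=Z_-\cup Z_+$. Its {\it faces} are
$Z_0,Z_-,Z_+,Z$, with boundaries $\emptyset,Z_0,Z_0,\pa Z$. A property of triads
is required of each face, with control in the corresponding face.

\begin{theorem}[Splitting {\cite[Lemmas 6, 7]{PQR}}]\label{split}
{\rm (i)} A controlled chain complex which is controlled contractible over $O$
is controlled equivalent to one with no basis elements over $C$.\\
{\rm (ii)} Let $B=B_-\cup B_+$, where $B_\pm$ and $B_0=B_-\cap B_+$ are closed
$ENR$s. A controlled quadratic Poincar\'e complex over $B$ is controlled
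equivalent to a union of Poincar\'e pairs over $B_\pm$ along a complex over
$B_0$. A cobordism between split complexes can be split relative to its ends.
If the decompositions are given only over $O$, the conclusions hold over $C$.
\end{theorem}

In \cite{PQR} the algebraic construction of Yamasaki \cite[2.5]{Y}, which
includes the relative case, reduces this to deforming a controlled isomorphism
to a bijection of bases over a given region. That is possible over a compact
region, by a deformation supported nearby \cite[8.4]{Q0}. In general, deform
first over the even shells. What remains is a direct sum of isomorphisms over
neighborhoods of the odd shells, and these are deformed separately. Neighborhood
retractions move the pieces in (ii) into $B_\pm$ and $B_0$.

We note a consequence. {\it A map from a polyhedron to $B$ which is a controlled
equivalence over $O$ becomes one over all of $B$ after attaching small cells
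away from $C$.} To see this, make the map 1-connected with cells of dimension
$\leq 2$, apply (i) to its algebraic mapping cone, and attach one cell for each
basis element.

\begin{theorem}[Surgery {\cite[\S 4]{PQR}}]\label{surg}
Let $f:(L,\pa L)\to(T,\pa T)$ be a normal map of dimension $k\geq 5$, where $T$
is a controlled Poincar\'e pair, controlled 1-connected over $B$, and $\pa f$ is
a controlled equivalence. Let $\Delta$ be a controlled null-cobordism of the
kernel. Then small surgeries in the interior of $L$ make $f$ a controlled
equivalence, and the kernel of their trace is controlled cobordant to $\Delta$
relative to the boundary. If $f$ is controlled 1-connected, only spheres of
dimension $2\leq j\leq k/2$ are needed. Moreover:
\begin{itemize}
\item[(i)] if the hypotheses hold over $O$, the conclusions hold over $C$;
\item[(ii)] if the kernel and $\Delta$ are controlled contractible over $O$, no
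surgeries are needed over $C$.
\end{itemize}
The first assertion also holds for $k=4$ when $f$ is an identity map.
\end{theorem}

We recall the steps, since Lemma \ref{sing} depends on them. Surgery on $f$, and
algebraic surgery on the interior of $\Delta$, make both highly connected. After
trivial surgeries when $k$ is even, $\Delta$ is the trace of algebraic surgery
on a family of kernel classes of degree $[k/2]$. These are represented by small
framed immersed spheres. For even $k$ the double points cancel algebraically and
are removed by the Whitney trick. For odd $k$ the spheres are embedded, and are
moved by regular homotopies with prescribed double points until their trace has
the quadratic structure of $\Delta$. Surgery on them kills the kernel.

There are boundedly many rounds of moves, and each move involves only basis
elements close to one another. So compactness is not used, and one may operate
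on just the basis elements near $C$, which gives (i). For (ii), first apply
Theorem \ref{split}(i). For $k=4$ the Whitney trick is replaced by the
controlled embedding theorem \cite[5.4]{FQ}. One applies it to the hyperbolic
pairs over the even shells, does those surgeries, and then treats the odd shells.

Theorem \ref{surg} applies to triads face by face. After surgery on one face,
attach the trace to the adjacent faces, and attach the cobordism between its
kernel and $\Delta$ to their null-cobordisms. For an identity map this is
{\it Wall realization}: every controlled quadratic Poincar\'e triad of the right
dimension is cobordant to the kernel of a normal bordism from the identity to a
controlled equivalence. The lowest face of the given manifold may have
dimension 4.

\begin{theorem}[Bestvina and Walsh, see {\cite{BFM}, \cite[4.4]{BFMW}}]\label{bw}
Let $W$ be a manifold of dimension $\geq 5$, and let $f:W\to T$ be a map to an
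$ENR$ which is controlled 1-connected over $B$. For every cover $\gamma$ of $T$
there is a homotopy of $f$, rel $\pa W$ and controlled over $B$, to a map which
is $(\gamma,1)$-connected over $T$. If over $O$ the map $f$ is already
$(\gamma',1)$-connected over $T$, with $\gamma'$ sufficiently fine, the homotopy
can be taken stationary over $C$.
\end{theorem}

The theorem of \cite{BFM} is for compact $W$ and a finite polyhedron $T$, with
control in any metric space: an $(\epsilon,1)$-connected map is
$c\epsilon$-homotopic rel $\pa W$ to a $UV^1$ map, for a universal constant $c$.
An $ENR$ may be replaced by a finely equivalent polyhedron. For the relative
statement use a control metric on $T$ which is greatly magnified over a
neighborhood of $C$. The homotopy is then so fine there that it can be damped
out without harm. For noncompact $W$, take a compact piece lying over a
neighborhood of a shell, do surgeries near its edge to make the hypothesis hold
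throughout, apply the compact theorem, and damp out the homotopy before it
reaches the edge. Treat the even shells in this way, and then the odd shells by
the relative statement.

\begin{lemma}[Handle exchange]\label{exch}
Let $T=T_-\cup T_+$ be an $ENR$ divided by a bicollared $ENR$ $T_0$. Let
$f:W\to T$ be a controlled 1-connected map from a manifold of dimension
$\geq 6$. Suppose that $f|\pa W$ is transverse to $T_0$, and that the inverse
image of $T_0$ in $\pa W$ is controlled 1-connected over $T_0$. Then $f$ is
controlled homotopic rel $\pa W$ to a transverse map for which $W_0\to T_0$ and
$W_\pm\to T_\pm$ are controlled 1-connected. If this already holds over $O$, the
homotopy can be taken stationary over $C$.
\end{lemma}
\begin{proof}
Make $f$ transverse. The image of $W_0$ is nearly dense, by the hypothesis on
$\pa W$. Join the nearby points of a net in $W_0$ by small disjoint arcs in $W$.
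They are cut by $W_0$ into subarcs, each lying on one side. Using the bicollar,
exchange the corresponding 1-handles by a small homotopy of $f$. Nearby points
of $W_0$ are now joined by small arcs in $W_0$.

Next choose a locally finite family of small circles generating the small loops
in $W_0$. They bound small disjoint embedded discs in $W$, transverse to $W_0$.
Exchange 2-handles along innermost subdiscs until each circle has been killed.
All of this happens near the original discs, so control is kept. Surgery on
circles creates no new loops, since $\dim W_0\geq 5$. Finally, a small arc or
disc in $W$ with boundary in $W_\pm$ can be cut off along $W_0$, so $W_\pm$ is
1-connected over $T_\pm$. No arcs or discs are needed over $C$.
\end{proof}

\section{Improving approximate homology manifolds}

Fix $m\geq 6$, an $(m+1)$-dimensional homology manifold with boundary $H$, and a
normal map to $(H,\pa H)$. Its kernel $\KK$ has arbitrarily fine representatives
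over $H$. So for any map of pairs $e:H\to T$ there are arbitrarily fine
representatives of $e_*\KK$ over $T$. Properly homotopic maps give arbitrarily
finely cobordant results, as one sees from the kernel of the product normal map
to $H\times[0,1]$.

Let $(B,\pa B)$ be a pair of $ENR$s, with a triad structure given over an open
set $O\subset\pa B$. The case $O=\pa B$ is that of an ordinary triad.

\begin{definition}
A {\it $\beta$-approximation} over $(B,O)$ consists of a triad $Z$, a map of
pairs $p:Z\to B$ which respects the faces over $O$, a normal map of triads
$L\to Z$ of dimension $m+1$, and a map of pairs $e:H\to Z$, such that:
\begin{itemize}
\item[(a)] $Z$ and $\pa Z$ are $\beta$-Poincar\'e and $(\beta,1)$-connected over
$B$ and $\pa B$, and the same holds for the faces $Z_0,Z_\pm$ over $O$;
\item[(b)] the kernel of $L\to Z$ is $\beta$-cobordant over $B$, as a pair, to
$(pe)_*\KK$.
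\end{itemize}
If $O\neq\pa B$ we also require $Z_0$ to be bicollared in $\pa Z$.
\end{definition}

\begin{prop}\label{improve}
Given $(B,O)$, a set $C\subset O$ closed in $\pa B$, and a cover $\alpha$ of $B$,
there is a cover $\beta$ with the following property. For every
$\beta$-approximation $Z$ over $(B,O)$ and every cover $\gamma$ of $Z$, there is
a $\gamma$-approximation $q:Y\to Z$ over $(Z,\pa Z)$, with $\dim Y=m+1$, such
that $q$ is an $\alpha$-equivalence of pairs over $B$ and an $\alpha$-equivalence
of triads over $C$.
\end{prop}

\begin{proof}
We say {\it coarse} for controlled over $B$, and {\it fine} for controlled over
$Z$. The fine scale is chosen after $Z$ and $\gamma$, and can be as small as we
wish. If $O\neq\pa B$ we shrink $O$ a bounded number of times, always keeping
$C$ inside it.

\smallskip\noindent{\bf Step I: the algebraic data.}
By fine surgeries on spheres of dimension $\leq 1$, make each face of $L$ finely
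1-connected over the corresponding face of $Z$. Let $K$ be the kernel of
$L\to Z$. Choose a fine representative $E$ of $e_*\KK$, and split its boundary by
Theorem \ref{split}(ii), so that $E$ is a fine Poincar\'e triad over $Z$. By (b)
the pair $K\oplus -E$ has a coarse null-cobordism $\Delta$. Over $O$ both $K$ and
$E$ are triads, so by Theorem \ref{split}(ii) we may assume that over $O$ it is a
null-cobordism of triads.

\smallskip\noindent{\bf Step II: inserting $-E$.}
The faces of $L$ are framed and have dimension $\geq 5$, so they are smoothable
and have fine handle decompositions. Let $V_0\subset L_0$ be the union of the
handles of index $\leq 2$. Decompose $L_\pm$ relative to $V_0$, and let $V_\pm$
be a collar on $V_0$ together with the handles of index $\leq 2$. Define
$V\subset L$ in the same way, relative to $V_-\cup V_+$. Then $L=U\cup_DV$, where
the frontier $D$ is a manifold triad with $\dim D_0=m-2\geq 4$.

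In a face of dimension $k$, the part $U$ is obtained from $D$ by handles of index
$\geq 3$, and $V$ is obtained from $D$ by handles of index $\geq k-2\geq 3$.
Hence the faces of $D$, $U$ and $V$ are all finely 1-connected over those of $Z$.

Wall realization over $Z$ gives a normal bordism $J$ from the identity of $D$ to
a fine equivalence of triads $h:D'\to D$, with kernel finely cobordant to $-E$.
Put
$$W=U\cup_DJ,\qquad Y=W\cup_{D'}\Cyl(h)\cup_DV,\qquad
L^Y=W\cup_{D'}\overline J\cup_DV,$$
where $\overline J$ is $J$ reversed. We call $W$ the {\it manifold part} of $Y$.
Collapsing $J$ and $\Cyl(h)$ gives a map $q:Y\to L\to Z$, whose kernel is
cobordant to $K\oplus -E$. We transport $\Delta$ to this kernel. Mapping
$\overline J$ to $\Cyl(h)$ gives a normal map $L^Y\to Y$, whose kernel is finely
cobordant to $E$.

From now on we change only $W$ and $q|W$, relative to $D'$, and we make the same
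changes in $L^Y$. Therefore:
\begin{itemize}
\item[(1)] each face of $Y$ remains finely Poincar\'e, being a union of two
manifolds along a fine equivalence;
\item[(2)] the kernel of $L^Y\to Y$ remains finely cobordant to $E$;
\item[(3)] a face of $Y$ is finely 1-connected over that of $Z$ whenever its
manifold part is, by van Kampen's theorem.
\end{itemize}
At present each face of $W$ is finely 1-connected, since $J$ is built from fine
handles of index $\geq 2$. We need the following lemma, proved below.

\begin{lemma}\label{sing}
Theorem \ref{surg} applies to the restriction of $q$ to a face of $Y$, or to
$\pa Y$, with all surgeries taking place in the manifold part.
\end{lemma}

\noindent{\bf Step III: surgery on the boundary faces over $O$.}
Apply Lemma \ref{sing} and Theorem \ref{surg}(i) to $Y_0$ and then to $Y_\pm$,
using $\Delta$. This makes them coarsely equivalent to $Z_0,Z_\pm$ over $O$.

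Attaching the kernels of the traces to $\Delta$ gives a coarse null-cobordism,
again called $\Delta$, of the new kernel as a pair. Over $O$ the kernel of
$\pa Y\to\pa Z$ is contractible, so its null-cobordism $\pa\Delta$ is a closed
complex there. This closed complex is itself null-cobordant over $O$, by the
statement about traces in Theorem \ref{surg}. Truncate that null-cobordism to its
basis elements over $O$, and use it to do algebraic surgery on $\pa\Delta$. After
shrinking $O$, we may thus assume that $\pa\Delta$ is coarsely contractible
over $O$.

\smallskip\noindent{\bf Step IV: restoring fine connectivity.}
The handles used in Step III have cores and cocores of dimension $\geq 3$. So the
maps $W_0\to Z_0$ and $W_\pm\to Z_\pm$ are still 1-connected with coarse control,
everywhere and not only over $O$. Apply Theorem \ref{bw} to $W_0$ and then to
$W_\pm$, extending each homotopy to the higher faces over a collar. These faces
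are now finely 1-connected. The homotopies are coarse, so the conclusions of
Step III persist.

\smallskip\noindent{\bf Step V: the rest of the boundary.}
This step is omitted if $O=\pa B$. Using the bicollar of $Z_0$, we may suppose
that $q|\pa Y$ is transverse to $Z_0$. Forget the splitting of $W_-\cup W_+$ away
from $O$. Apply Lemma \ref{sing} and Theorem \ref{surg}(ii) to $\pa Y\to\pa Z$,
using $\pa\Delta$. This makes it a coarse equivalence, with no change over a
smaller $O$.

The manifold part of $\pa Y$ now maps to $\pa Z$ by a coarsely 1-connected map,
since $\pa Y$ is obtained from it by fine cells of dimension $\geq 3$. Over $O$
it is finely 1-connected, by Step IV. By the relative form of Theorem \ref{bw}
we make it finely 1-connected everywhere. Lemma \ref{exch}, with fine control,
then splits it again into finely 1-connected faces $W_0,W_\pm$. Neither operation
changes anything on $D'$ or over $C$.

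\smallskip\noindent{\bf Step VI: the top face.}
Now $\pa Y\to\pa Z$ is a coarse equivalence, and $\Delta$ provides a
null-cobordism of the kernel of $Y\to Z$ relative to the boundary. By Lemma
\ref{sing} we make $q$ a coarse equivalence. As in Step V, the map $W\to Z$ is
then coarsely 1-connected, and Theorem \ref{bw} makes it finely 1-connected.

By (1) and (3), $Y$ satisfies (a) over $(Z,\pa Z)$. Let $s$ be a homotopy inverse
of the map of pairs $q$, and equip $Y$ with $se:H\to Y$. Since $qse\simeq e$, the
complex $E$ is finely cobordant to $(qse)_*\KK$. So (2) gives (b). The coarse
estimates came from a bounded number of applications of Chapter 1 over $B$, so
$\beta$ does not depend on $Z$ or $\gamma$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{sing}:}
Let $k\geq 5$ be the dimension of the face. Up to fine equivalence the face is
obtained from its manifold part by attaching cells of dimension $\geq k-2$, and
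$k-2>k/2$. So small spheres of dimension $\leq k/2$ can be pushed into the
manifold part. Also, small loops in the manifold part bound small discs there
whenever they do so in the face. Thus all the spheres, regular homotopies and
Whitney discs in the proof of Theorem \ref{surg} can be found in $W$.

To compute their effect, regard $W$ as a submanifold of $L^Y$. The kernel of
$L^Y\to Z$ is the orthogonal sum of the kernels of $L^Y\to Y$ and $Y\to Z$. The
first summand is carried by $\overline J$, which misses the interior of $W$. A
sphere in $W$ which dies in $Z$ therefore lies in the second summand, whose
quadratic structure computes its intersections and self-intersections. Surgery on
it is an ordinary surgery on the manifold $L^Y$. It leaves the first summand
alone, and has the usual algebraic effect on the second. \qed

\section{Passage to the limit}

The first lemma is an inverse limit form of the construction in \cite{BFMW}.

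\begin{lemma}\label{limit}
Let $q_i:Z^{i+1}\to Z^i$ $(i\geq 1)$ be maps of triads of bounded dimension.
Suppose that $Z^{i+1}$ is $\alpha_i$-Poincar\'e of dimension $k$ over $Z^i$, and
that $q_{i+1}$ is an $\alpha_i$-equivalence of triads over $Z^i$. If each
$\alpha_i$ is sufficiently fine, in terms of $Z^1\leftarrow\dots\leftarrow Z^i$,
then the faces of $Z^\infty=\varprojlim Z^i$ are homology manifolds with the
specified boundaries. The projection $Z^\infty\to Z^2$ is an equivalence of
triads, as small over $Z^1$ as we wish.
\end{lemma}
\begin{proof}
Give each $Z^j$ a metric with compact closed balls, scaling the one on $Z^1$ to
suit the last assertion. Choose $\alpha_i$ so that the images of its members in
$Z^j$ have diameter $<2^{-i}$ for all $j\leq i$. The limit is locally compact and
finite-dimensional, with proper projections $\pi_i$.

For $i\geq 2$ let $s_i:Z^i\to Z^{i+1}$ be a homotopy inverse of $q_i$, controlled
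over $Z^{i-1}$. The composites $s_l\cdots s_i$, projected to any fixed $Z^j$,
converge uniformly as $l\to\infty$. They define maps $t_i:Z^i\to Z^\infty$ with
$t_i=t_{i+1}s_i$. Concatenating the homotopies $q_ls_l\simeq 1$ gives
$\pi_it_i\simeq 1$. Concatenating the homotopies
$$t_l\pi_l=t_{l+1}s_lq_l\pi_{l+1}\simeq t_{l+1}\pi_{l+1}\qquad(l\geq i)$$
gives $t_i\pi_i\simeq 1$. Both concatenations converge and respect faces. Their
tracks have diameter at most $c2^{-i}$ in $Z^j$ for $j<i$, with $c$ a constant.

So the identity of each face of $Z^\infty$ is homotopic, by arbitrarily small
homotopies, to maps which factor through $ENR$s. The face is therefore locally
contractible, and hence an $ENR$. Moreover $\pi_{i+1}$ transports duality from
$Z^{i+1}$, so $Z^\infty$ is Poincar\'e over each $Z^j$ with arbitrarily small
control. The inverse images of small balls in the $Z^j$ form a basis for the
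topology. Taking the direct limit of the duality maps over the neighborhoods of a
point $x$ gives
$$H_r(Z^\infty,Z^\infty\setminus\{x\})\cong
H^{k-r}(\{x\},\{x\}\cap\pa Z^\infty).$$
The same argument applies to the other faces.
\end{proof}

The lemma applies in particular to spaces without boundary. The next lemma lets
us put a noncompact construction back into a larger space. A cover of
$X\setminus A$ {\it shrinks at $A$} if each member has diameter less than its
distance from $A$.

\begin{lemma}\label{glue}
Let $X$ be a homology manifold, possibly with boundary, and let $A\subset X$ be
closed. Let $g:Y\to X\setminus A$ be an $\alpha$-equivalence of pairs from a
homology manifold of the same dimension, where $\alpha$ shrinks at $A$. Give
$X'=A\cup Y$ the topology generated by the open sets of $Y$ and the inverse
images of open sets under $1\cup g:X'\to X$. Then $X'$ is a homology manifold,
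and $1\cup g$ is a controlled equivalence rel $A$.
\end{lemma}
\begin{proof}
The space $X'$ is locally compact, metrizable and finite-dimensional. Because
$\alpha$ shrinks at $A$, the homotopy inverse of $g$ and both homotopies extend
continuously by the identity on $A$. They carry the local contractibility of $X$
at $a\in A$ over to $X'$. They also preserve the complement of $a$, so that
$(X',X'\setminus\{a\})\simeq(X,X\setminus\{a\})$. The same applies to the
boundary.
\end{proof}

\section{Codimension 1 transversality}

Call a homology manifold $X$, not necessarily compact, {\it framed} if it is the
target of a normal map. This property passes to open subsets and to properly
homotopy equivalent homology manifolds. By manifold transversality it also passes
to bicollared hypersurfaces.

An {\it $\alpha$-cobordism} of $X$ is a homology manifold $W$ with boundary
$X\sqcup X'$, together with a map
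$$G:(W;X,X')\to X\times([0,1];\{0\},\{1\})$$
which is the identity on $X$ and an $\alpha$-equivalence over $X\times[0,1]$,
respecting the two ends. We write $g:X'\to X$ for its restriction. The cobordism
is {\it trivial} over an open set $U\subset X$ if $G$ is a homeomorphism over
$U\times[0,1]$. Small cobordisms can be stacked.

\begin{theorem}\label{eucl}
Let $X$ be a framed $m$-dimensional homology manifold without boundary, and let
$\varphi:X\to\R^q$ be transverse to $0$ near a closed set $C$. Suppose that
$m-q\geq 5$. For every cover $\alpha$ of $X\times[0,1]$ and every continuous
$\theta:X\to(0,\infty)$ there are an $\alpha$-cobordism of $X$, trivial near $C$,
and a transverse map $\varphi':X'\to\R^q$ with
$|\varphi'-\varphi g|<\theta g$. Near $C$ the map $\varphi'$ and its retraction
agree with the given ones.
\end{theorem}

\begin{proof}[Proof for $q=1$]
Let $\varphi$ be transverse on the open set $O\supset C$. Choose closed sets
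$C',C''\subset O$ with $C\subset\operatorname{int}C'$ and
$C'\subset\operatorname{int}C''$. Put
$$X^\circ=X\setminus C',\qquad H=B=X^\circ\times(0,1],\qquad \pa B=X^\circ.$$
Then $B$ is the complement of the closed set
$A=X\times\{0\}\cup C'\times[0,1]$ in $X\times[0,1]$. Refine $\alpha$ on $B$ so
that it shrinks at $A$. Over $O^\circ=O\setminus C'$ the sets
$\{\pm\varphi\geq 0\}$ give a triad structure, with lowest face the bicollared
homology manifold $N=\varphi^{-1}(0)\cap O^\circ$. The normal map to $X$ induces
one to $H$.

\smallskip\noindent{\bf The first approximation.}
Take a polyhedron finely equivalent to $N$, and a subpolyhedron $R$ of it which
covers a neighborhood of $N\cap C''$. Map $R\times[-1,1]$ to the bicollar of $N$.
By the consequence of Theorem \ref{split}, we can attach cells away from a
smaller bicollar over $C''$ to obtain an arbitrarily small equivalence
$p:X^1\to X^\circ$ from a polyhedron.

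Approximate $\varphi p$ by a $PL$ function whose zero set is bicollared, and
which over a neighborhood of $C''$ has zero set $R\times\{0\}$ and the same sign
as $\varphi p$. This splits $X^1$ into two parts $X^1_\pm$, with
$p(X^1_\pm)\subset\{\pm\varphi>-\theta/2\}$. After shrinking $O$ about $C''$, the
map $p$ is a small equivalence of triads over $O^\circ$.

Let $Z^1=B\cup\Cyl(p)$, with boundary $X^1$. Let $e:H\to Z^1$ be a small homotopy
inverse of the collapse $Z^1\to B$. Compose the normal map to $H$ with $e$, and
make its boundary transverse to $Z^1_0$. Then $Z^1$ is a $\beta$-approximation
over $(B,O^\circ)$, where $\beta$ may be prescribed in advance.

\smallskip\noindent{\bf The limit.}
Apply Proposition \ref{improve}, with the closed set $C''\setminus C'$, to obtain
$Z^2\to Z^1$. Then apply it repeatedly in the case of ordinary triads to obtain
$Z^{i+1}\to Z^i$.

The choices are made in the following order. Once $Z^i$ is known, choose
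$\alpha_i$ as in Lemma \ref{limit}. Let $\beta_i$ be the cover which Proposition
\ref{improve} assigns to $Z^i$ and $\alpha_i$, taken to refine $\alpha_i$. Then
construct $Z^{i+1}$ with $\gamma=\beta_i$.

Lemma \ref{limit} gives a homology manifold triad $Z^\infty$. The map
$Z^\infty\to B$ is a small equivalence of pairs, and a small equivalence of triads
over $C''\setminus C'$.

\smallskip\noindent{\bf Gluing.}
By Lemma \ref{glue}, $A\cup Z^\infty$ is a small cobordism of $X$, trivial over
$\operatorname{int}C'$. Its other end $\widehat X=C'\cup\pa Z^\infty$ is the union
of the closed sets
$$\widehat X_\pm=(C'\cap\{\pm\varphi\geq 0\})\cup Z^\infty_\pm.$$
Apply Lemma \ref{glue} to the faces over $\operatorname{int}C''$. It shows that
the $\widehat X_\pm$ are homology manifolds with common boundary
$N'=\widehat X_-\cap\widehat X_+$.

It remains to provide a bicollar. Choose $\lambda:N'\to[0,1]$ which vanishes near
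$C$ and is positive outside $\operatorname{int}C'$, and set
$$X'=\widehat X_-\cup\{(x,t)\in N'\times\R:|t|\leq\lambda(x)\}\cup\widehat X_+.$$
Where $\lambda>0$ the inserted segments form a bicollar of $N'\times\{0\}$. Over
$\operatorname{int}C'$ they are prolonged by the given bicollar. So $X'$ is a
homology manifold in which $N'$ is bicollared, and near $C$ nothing has changed.

The collapse $X'\to\widehat X$ is cell-like. Its mapping cylinder is an
arbitrarily small cobordism, trivial near $C$, which we stack on the previous one.
Finally let $\varphi'$ be the collar coordinate near $N'$ and $\varphi$ near $C$.
Extend it by a partition of unity, so that it has sign $\pm$ on the two sides of
$N'$ and lies within $\theta g$ of $\varphi g$. This is possible because the two
sides map into $\{\pm\varphi>-\theta/2\}$.
\end{proof}

\section{Codimension $q$ transversality}

\begin{proof}[Proof of Theorem \ref{eucl} for $q>1$]
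We use induction on $q$. Write $\varphi=(\psi,\varphi_q)$. Let $C'$ be a closed
neighborhood of $C$ near which $\varphi$ is transverse. Remove from $X$ the part
of $C'$ lying outside a product neighborhood of $\varphi^{-1}(0)$. This is a
closed set on which $\varphi\neq 0$. If $\alpha$ shrinks and $\theta$ tends to $0$
at this set, it can be restored at the end by Lemma \ref{glue}, and no zeros
appear near it. So we may assume that $C$ lies in the product neighborhood. Then
$\varphi_q$ is transverse near $C$.

By the case $q=1$ we may assume that $\varphi_q$ is transverse everywhere. Its
zero set $Y$ is a framed $(m-1)$-dimensional homology manifold, and $\psi|Y$ is
transverse near $C\cap Y$. By induction there is a small cobordism $W_Y$ from $Y$
to $Y'$, trivial near $C$, and a transverse $\psi':Y'\to\R^{q-1}$.

Using a thin bicollar of $Y$, identify a closed neighborhood of $Y\times\{1\}$ in
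$X\times[0,1]$ with $Y\times D_2$. Here $D_r$ is the half-disc of radius $r$, and
its flat side lies in $X\times\{1\}$. Write $D_2=D_1\cup([1,2]\times S)$, with $S$
a semicircle. Replace $Y\times D_2$ by
$$(Y'\times D_1)\cup(W_Y\times S),$$
with the end $Y$ of $W_Y$ at radius 2 and the end $Y'$ at radius 1. The pieces are
homology manifolds glued along parts of their boundaries. The result is a small
cobordism of $X$, trivial near $C$, whose other end $X'$ contains
$Y'\times[-1,1]$.

Take $\varphi_qg$ as the last coordinate of $\varphi'$. For the other coordinates
take $\psi g$, altered near $Y'\times\{0\}$ to be $(y,t)\mapsto\psi'(y)$. Near $C$
this is no alteration. The map $\varphi'$ is transverse, with zero set
$\psi'^{-1}(0)\times\{0\}$.
\end{proof}

\begin{lemma}\label{chart}
An open subset $U$ of a closed homology manifold $M$ is framed if the Spivak
normal fibration $\nu$ of $M$ is trivial over $U$.
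\end{lemma}
\begin{proof}
Compose the Spivak collapse map $S^{m+k}\to T(\nu)$ with the map
$T(\nu)\to U^+\wedge S^k$ given by a trivialization. This yields a proper map from
an open subset of $S^{m+k}$ to $U\times\R^k$. Make its second coordinate
transverse to $0$. The inverse image is a framed manifold, and maps properly to
$U$ with degree 1 by the Thom isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enlarge $C$ by a closed set whose image misses $Q$. We can then write
$M=C\cup C_1\cup\dots\cup C_l$, with $C_j$ compact and contained in an open set
$U_j$ such that $\nu$ is trivial over $U_j$, and $f(\overline U_j)$ lies in a
bundle chart $Q_j\times\R^q$. We use induction on $l$.

On $U=U_1$ write $f=(f_1,\varphi)$. Let $C'$ be a closed neighborhood of $C$ near
which $f$ is transverse. By Lemma \ref{chart} we may apply Theorem \ref{eucl} to
$\varphi$, relative to $C'\cap U$. Take $\alpha$ to shrink, and $\theta$ to tend
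to $0$, at the frontier of $U$. By Lemma \ref{glue} the resulting cobordism extends
to a small cobordism $W$ from $M$ to $M'=(M\setminus U)\cup U'$, which is trivial
over $\operatorname{int}C'$.

Let $r$ be the retraction onto $N'=\varphi'^{-1}(0)$. Choose a map $\rho:U'\to U'$
which moves points along the fibres of $r$, equals $r$ near $N'$, and is the
identity outside a thin neighborhood of $N'$. Define $f'=f$ on $M\setminus U$, and
$f'=(f_1g\rho,\varphi')$ on $U'$. This is continuous and homotopic to $fg$. It is
transverse on $U'$. Over $\operatorname{int}C'$ it equals $f$, since $f_1$ is
already constant on the fibres of $r$ there. So $f'$ is transverse near
$g^{-1}(C\cup C_1)$. The homotopy from $fg$ to $f'$, placed on a collar, extends
$f\sqcup f'$ over $W$.

If the cobordism is small enough then $W\to M$ and $M'\to M$ are simple homotopy
equivalences \cite{Fe}, so $W$ is an $s$-cobordism. The Spivak fibration of $M'$
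is $g^*\nu$, which is trivial over $g^{-1}(U_j)$. If the changes are small enough,
$f'$ maps the closure of $g^{-1}(U_j)$ into $Q_j\times\R^q$. Thus the inductive
hypothesis applies to $f'$, the closed set $g^{-1}(C\cup C_1)$, and the $l-1$
remaining charts.
\end{proof}

\section{Submanifolds of dimension at most 4}

The invariant $i$ is unchanged on passing to a nonempty connected open subset, to
a boundary component, or to a product with $\R^q$ \cite{Q2}. For $m\geq 6$ and any
integer $i$, there is a closed connected homology manifold with invariant $i$ and
a degree 1 map to the torus $T^m$ (\cite[\S 7]{BFMW}, \cite[\S 1]{JR}). This
construction starts from a manifold, and does not use \cite[16.6]{FP}.

\begin{cor}\label{five}
For every integer $i$ there is a closed connected oriented 5-dimensional homology
manifold $N$ with $i(N)=i$ and a map of nonzero degree to $T^5$.
\end{cor}
\begin{proof}
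Take $M\to T^6$ as above, and apply Theorem \ref{main} to $T^5\subset T^6$. The
inverse image maps to $T^5$ with total degree 1, so some component $N$ maps with
nonzero degree. Since $N\times\R$ is open in a homology manifold $s$-cobordant to
$M$, we have $i(N)=i(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
(i) If $i(M)=0$, the mapping cylinder of a resolution is an $s$-cobordism to a
topological manifold, where transversality holds \cite{KS,Q3}. A map which misses
$Q$ is transverse.

Conversely, let $f$ be $s$-cobordant to a transverse map $f':M'\to P$, and put
$N=f'^{-1}(Q)$. If $N$ is empty, composing $f'$ with the equivalence $M\to M'$
gives a map homotopic to $f$ which misses $Q$. Suppose that $N$ is nonempty and
resolvable. The latter is automatic for $n\leq 2$, since $N$ is then a manifold.
Then $M'$ has a nonempty resolvable open subset, namely an open subset of
$N\times\R^q$. So $i(M)=i(M')=0$.

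(ii) Take a connected $M$ with $i(M)\neq 0$ and a map of nonzero degree to $T^m$,
using Corollary \ref{five} if $m=5$. Let $f$ be the composite with a projection to
$P=T^q$, and let $Q$ be a point. The pullback of the generator of $H^q(T^q)$ is
nonzero, so $f$ cannot be deformed off $Q$.
\end{proof}

\section{Homology manifold bordism and normal invariants}

We now prove Theorem \ref{nored}. The Poincar\'e complexes of \cite{HLWW} are
unions of two manifolds along a homotopy equivalence. That paper reports
Weinberger's suggestion that realizing such complexes by homology manifolds should
be simpler than the general problem. We carry this out for a 7-dimensional
example. All spaces in this chapter, except $K(\Z/3,2)$ and classifying spaces,
are compact.

Let $\LL_\bullet$ be the 0-connective quadratic $L$-spectrum of $\Z$, let
$\LL_\bullet\langle1\rangle$ be its 1-connective cover, and let $\LL^\bullet$ be
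the 0-connective symmetric $L$-spectrum. We use the following facts from
\cite[\S\S 16--18]{R2}.
\begin{itemize}
\item An oriented $k$-manifold $F$ has a fundamental class
$[F]_\LL\in H_k(F;\LL^\bullet)$, and likewise for manifolds with boundary.
\item For closed $F$ we have $[F,G/TOP]=H_k(F;\LL_\bullet\langle1\rangle)$.
\item The normal invariant $x$ of a homotopy equivalence $h:F'\to F$ satisfies
$(1+T)x=h_*[F']_\LL-[F]_\LL$.
\item The map $1+T:\LL_\bullet\to\LL^\bullet$ is an equivalence away from 2.
\end{itemize}

\medskip
\noindent{\bf Theorem} (Pedersen, Quinn and Ranicki \cite{PQR})
{\it Let $B$ be a compact $ENR$ and $k\geq 4$. For all small $\epsilon>0$ there is
$\delta>0$ such that every $(\delta,1)$-connected map $F\to B$ from a closed
$k$-manifold has a surgery exact sequence
$$H_{k+1}(B;\LL_\bullet)\to{\mathcal S}_{\epsilon,\delta}(F)\to[F,G/TOP]\to
H_k(B;\LL_\bullet).$$
Here ${\mathcal S}_{\epsilon,\delta}(F)$ is the set of $\delta$-equivalences over
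$B$ from manifolds to $F$, modulo homeomorphisms commuting up to
$\epsilon$-homotopy.}

\medskip
The last map is induced by $F\to B$, and the sequence is natural in the control
space.

A {\it patch space} will mean $X=W\cup\Cyl(h)\cup V$, where $W$ and $V$ are
oriented 7-manifolds and $h:\pa W\to F=\pa V$ is a homotopy equivalence.

\begin{prop}\label{example}
There is a simply connected patch space $X$, with $F=S^2\times S^4$, such that:
\begin{itemize}
\item[(i)] the inclusions of $F$, $W$ and $V$ in $X$ are 2-connected;
\item[(ii)] the normal invariant of $h$ maps to $0\in H_6(X;\LL_\bullet)$;
\item[(iii)] $X$ receives no degree 1 map from a closed topological manifold.
\end{itemize}
\end{prop}
\begin{proof}
The $K3$ surface is almost parallelizable, so $K3\to S^4$ is a degree 1 normal map
in the usual sense, with surgery obstruction $\pm2\in L_4(\Z)$. Its product with
$S^2$ has zero surgery obstruction, and is therefore normally bordant to a homotopy
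equivalence $h:F'\to F$ from a smooth spin manifold. The normal invariant $x$ of
$h$ is the image of $\pm2[S^2]\in H_2(S^2;L_4(\Z))$.

Let $K=K(\Z/3,2)$, with fundamental class $u$. Map $F$ to $K$ through a generator
$S^2\to K$. Then $F$ bounds a spin manifold over $K$, and we claim that $F'$ does
too.

The class of $F'$ is that of $S^2\times K3$. It lies in the reduced group
$\widetilde\Omega^{Spin}_6(K)$, which is 3-primary, and comes from
$H_2(K;\Omega_4^{Spin})=\Z/3$. In the 3-local Atiyah--Hirzebruch spectral sequence
the differential $d_5:H_7(K)\to H_2(K;\Omega^{Spin}_4)$ satisfies
$$\langle u,d_5z\rangle=\pm\langle(P^1\beta-\beta P^1)u,z\rangle
=\pm\langle P^1\beta u,z\rangle .$$
This is the operation behind Thom's nonrepresentable classes \cite{Th}. Now
$\beta P^1\beta u\neq 0$, being one of the polynomial generators of $H^*(K;\Z/3)$.
A mod 3 class which vanishes on all integral cycles is the reduction of an integral
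class, and so is killed by $\beta$. Hence $P^1\beta u$ is nonzero on some integral
cycle, and $d_5$ is onto. This proves the claim.

Choose spin null-bordisms $W$ of $F'$ and $V$ of $F$ over $K$. By surgery on spheres
of dimension $\leq 2$, make them simply connected with $\pi_2$ mapping
isomorphically to $\pi_2(K)$. Then $X$ is simply connected, and $\pi_2(X)=\Z/3$ is
generated by $S^2\subset F$. This gives (i).

The image $\overline x$ of $x$ in $H_6(X;\LL_\bullet\langle1\rangle)$ is killed by 3.
It is nonzero in
$$H_6(X;\LL_\bullet\langle1\rangle)[1/2]=H_2(X;L_4(\Z))[1/2]=\Z/3.$$
Both $[F']_\LL$ and $[F]_\LL$ vanish in $X$, since $F'$ and $F$ bound there. So
$(1+T)\overline x=0$. As $\overline x$ has odd order, its image in
$H_6(X;\LL_\bullet)$ is zero. This gives (ii).

Finally consider the exact sequence
$$H_7(X;\LL_\bullet)\to H_7(X;L_0(\Z))\to H_6(X;\LL_\bullet\langle1\rangle)\to
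H_6(X;\LL_\bullet).$$
If $X$ received a degree 1 map from a manifold, the image of the
$\LL^\bullet$-fundamental class would make the first map onto after inverting 2.
The last map would then be injective after inverting 2, contrary to what we have
shown about $\overline x$. This gives (iii).
\end{proof}

A {\it $\delta$-control} on a patch space $X$ is a homotopy equivalence $p:X\to B$ to
an $ENR$ which is constant on the rays of $\Cyl(h)$, is $(\delta,1)$-connected on
each of $F$, $W$ and $V$, and over which $h$ is a $\delta$-equivalence. Such an $X$
is controlled Poincar\'e over $B$.

\begin{lemma}\label{patch}
Given $B$ and $\epsilon>0$ there is $\delta>0$ with the following property. For every
$\delta$-control $p:X\to B$ on a patch space and every $\eta>0$, there are a patch
space $X'$ and an $\eta$-control $X'\to X$ which is an $\epsilon$-equivalence
over $B$.
\end{lemma}
\begin{proof}
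We first arrange that $F\to X$ is a 1-connected map with control over $B$, in the
sense of Chapter 1. Take a small handle decomposition of $V$ relative to $F$, and
trade away the handles of index 0 and 1 \cite[\S 6]{Q0}. The attaching circles of the
2-handles are small and bound small discs, so they can be isotoped into disjoint
small balls in $F$. After a small homotopy, cancelling inverse images of the centres
in pairs along small arcs, $h$ is a homeomorphism over these balls. We may therefore
remove the 2-handles from $V$ and attach them to $W$, extending $h$ by the identity.
Then do the same with the roles of $V$ and $W$ exchanged.

This changes the patch space only by a controlled equivalence over $B$. Both pieces
are now built from their boundaries by small handles of index $\geq 3$. So $F$, $W$
and $V$ all map to $X$ by maps which are controlled 1-connected over $B$.

By Theorem \ref{bw}, deform $F\to X$ to a map $q_F$ which is as finely 1-connected as
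we wish. Compare the surgery exact sequences for $q_F$ and $pq_F$. The map $p$ induces
an isomorphism on $H_*(-;\LL_\bullet)$. The normal invariant of $h$ vanishes in
$H_6(B;\LL_\bullet)$, and so in $H_6(X;\LL_\bullet)$. It is therefore the normal
invariant of a fine structure over $X$. Over $B$ this structure differs from $h$ by
the action of an element of $H_7(B;\LL_\bullet)$. Lift that element to
$H_7(X;\LL_\bullet)$ and let it act. We obtain a fine structure over $X$ which is
equivalent to $h$ over $B$. In other words, $h$ is controlled homotopic over $B$ to a
map $h':\pa W\to F$ which is a fine equivalence over $X$.

Let $X'=W\cup\Cyl(h')\cup V$. It has a controlled equivalence to $X$ over $B$. Deform
this so that on $\Cyl(h')$ it is the projection to $F$ followed by $q_F$. Then apply
Theorem \ref{bw} to $W$ and $V$, relative to their boundaries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nored}]
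Let $X^1$ be the patch space of Proposition \ref{example}. By (i) and Theorem
\ref{bw}, with $B$ a point, $F\to X^1$ is homotopic to an arbitrarily finely
1-connected map. By (ii) and the surgery exact sequence over $X^1$, there is an
arbitrarily fine structure on $F$ with the same normal invariant as $h$. Since $F$ is
simply connected and $L_7(\Z)=0$, the normal invariant determines the uncontrolled
structure. So $h$ is homotopic to an arbitrarily fine equivalence over $X^1$. The last
paragraph of the proof of Lemma \ref{patch} now gives a patch space $X^2$ with an
arbitrarily fine control $X^2\to X^1$.

Apply Lemma \ref{patch} repeatedly, choosing the constants in the same order as in
Chapter 4. By Lemma \ref{limit} the inverse limit is a closed 7-dimensional homology
manifold $M\simeq X^1$. By Proposition \ref{example}(iii) it receives no degree 1 map
from a closed topological manifold.

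For $m>7$ take $M\times S^{m-7}$. A degree 1 map from a manifold to this product, made
transverse to $M\times\{*\}$, would restrict to a degree 1 map to $M$. Finally, a $TOP$
reduction of the Spivak normal fibration would give a degree 1 map from a manifold, by
the Browder--Novikov construction.
\end{proof}

\begin{cor}
For every $m\geq 7$ there is a finite polyhedron $K$ such that the image of
$\Omega^H_m(K)\to H_m(K)$ is strictly larger than that of
$\Omega^{TOP}_m(K)\to H_m(K)$.
\end{cor}
\begin{proof}
Take $K$ homotopy equivalent to a homology manifold as in Theorem \ref{nored}, and
consider its fundamental class.
\end{proof}

\end{document}
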